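\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\seq}{\subseteq}
\newcommand{\dist}{{\sf dist}}
\newcommand{\acc}{{\sf acc}}
\newcommand{\Poi}{{\rm Poisson}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{A $2^{\Omega(n^{1/4})}$ Queries Adaptive Lower Bound\\ for Tolerant Testing of Unateness and Monotonicity}
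\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\thispagestyle{empty}

\begin{abstract}
We prove that every non-trivial tolerant testing problem with constant parameters, for unateness or for monotonicity, has mildly exponential query complexity. For any constant $\eps\in(0,1/4)$, it takes $2^{\Omega(n^{1/4})}$ queries to decide whether $f:\{0,1\}^n\to\{0,1\}$ is $\eps$-close to monotone or $(1/2-\eps)$-far from unate. The bound holds for adaptive testers with two-sided error, and for quantum testers. It remains super-polynomial for $o(1)$-close versus $(1/2-\wt O(1/\sqrt n))$-far, which is essentially the largest distance from unateness that a function can have.
\end{abstract}

\section{Introduction}\label{sec:intro}

Call $f:\{0,1\}^n\to\{0,1\}$ \emph{unate} if it becomes monotone once some of its variables are negated. An \emph{$(\eps_1,\eps_2)$-tolerant tester} for a property~\cite{PRR} must accept the functions that are $\eps_1$-close to the property and reject those that are $\eps_2$-far from it, each with probability at least $2/3$. Both for unateness and for monotonicity the distance is never more than $1/2$. We show that for \emph{all} constants $0<\eps_1<\eps_2<1/2$, a tolerant tester for either property needs $2^{\Omega(n^{1/4})}$ queries, even if it is adaptive.

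The case $\eps_1=0$, $\eps_2=\eps$ is well understood. The first unateness tester, due to Goldreich et al.~\cite{GGLRS}, makes $O(n^{1.5}/\eps)$ queries. Khot and Shinkar~\cite{KS} used adaptivity to bring this down to $O(n\log(n)/\eps)$, and Baleshzar et al.~\cite{BCPRS} removed the logarithm. For constant $\eps$ the answer is now known to be $\wt\Theta(n^{2/3})$~\cite{CWX,CW}, and the answer for monotonicity is $n^{1/2\pm o(1)}$~\cite{KMS,CCCPS}.

Much less is known when $\eps_1<\eps_2$ are positive constants. Agnostic learning gives testers with $2^{\wt O(\sqrt n)}$ queries~\cite{BT,KKMS}. Against adaptive testers, the best lower bounds that we know of in the literature are polynomial: $\wt\Omega(n)$ for unateness, by Levi and Waingarten~\cite{LW}, and the non-tolerant bound of~\cite{CCCPS} for monotonicity. Against non-adaptive testers, Pallavoor, Raskhodnikova and Waingarten~\cite{PRW} proved mildly exponential bounds for inverse polynomial $\eps_1,\eps_2$. Chen, De, Li, Nadimpalli and Servedio then reached a constant gap in the following theorem, which is the closest to our work.

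\begin{theorem}[Non-adaptive tolerant testing~\cite{CDLNS}]\label{thm:CDLNS}
For every $\gamma\in[1/\sqrt n,1)$ there are $\eps_1=\Theta(\gamma)$ and $\eps_2=\eps_1+\Theta(\gamma)$ such that a non-adaptive $(\eps_1,\eps_2)$-tolerant tester for monotonicity, or for unateness, needs $2^{\Omega(n^{1/4}/\sqrt\gamma)}$ queries.
\end{theorem}

The hard functions in~\cite{PRW,CDLNS} conceal a set of ``action'' variables, and the tester fails because it cannot change many of them while leaving the other variables alone. This is no obstacle to an adaptive tester, which can locate influential variables by binary search, as in~\cite{KS}. Note also that Theorem~\ref{thm:CDLNS} concerns particular values of $\eps_1$ and $\eps_2$. It leaves open whether nearly monotone functions can be told apart from functions at distance, say, $0.49$.

\subsection{Our result}\label{sec:results}

Our theorem removes both restrictions.

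\begin{theorem}\label{thm:main}
There is an absolute constant $C$ for which the following holds. Let $n\geq2$ and $\eps,\delta\in(0,1/4)$, and suppose that
\[
\kappa:=\eps\cdot\sqrt{\frac{\delta}{\ln(1/\delta)}}\cdot n^{1/4}\;\geq\; C\ln n .
\]
Consider an algorithm with query access to $f:\{0,1\}^n\to\{0,1\}$ that accepts with probability at least $2/3$ if $f$ is $\eps$-close to monotone, and rejects with probability at least $2/3$ if $f$ is $(1/2-\delta)$-far from unate. Then it makes at least $2^{\kappa/C}$ queries. The algorithm may be adaptive, and it may be quantum.
\end{theorem}

Since monotone functions are unate, an $(\eps,1/2-\delta)$-tolerant tester for either property is such an algorithm. Taking $\eps$ and $\delta$ to be small constants gives the bound $2^{\Omega(n^{1/4})}$ for all constants $0<\eps_1<\eps_2<1/2$. We do not prove a matching upper bound here.

The range of $\delta$ is optimal up to a polylogarithmic factor. For $\eps=1/\ln n$ and $\delta=(\ln n)^7/\sqrt n$ the theorem still gives $n^{\Omega(\log n)}$ queries, whereas \emph{every} function is $(1/2-\Omega(1/\sqrt n))$-close to unate. To see this, keep $f$ on the middle layer, and put either $1$ above it and $0$ below it, or the reverse. Both functions are unate, and each point off the middle layer is an error for exactly one of them.

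We now describe the proof. Our functions are unions of random \emph{tubes}. A tube is specified by two disjoint sets $T,A$ of $w=\Theta(\delta\sqrt n)$ coordinates each. It consists of the points that are all ones on $T$ and have unusually few ones on $A$. Thus it is a small part of the monotone term $\bigwedge_{i\in T}x_i$. When the tubes are independent, the missing parts of their terms are spread evenly over the hypercube, and we show that the union of the tubes is almost uncorrelated with every unate function.

In the second distribution the tubes come in large \emph{clusters}. The tubes of a cluster have the same set $W=T\cup A$, but they split it in different ways. Their missing parts then overlap heavily, since all of them lie in the small set of points with many ones on $W$. Consequently, completing every tube to its term changes the function very little.

An adaptive tester may well learn $T$ and $A$ for each tube that it meets, and we make no attempt to prevent this. What is hidden is the overlap, which takes place only at points that the tubes of the cluster do not contain. To notice it, the tester has to find two tubes of one cluster. But a given cluster covers a given point with probability $2^{-\Omega(\kappa)}$, whatever the point is.

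Random terms of width about $\sqrt n$ go back to Talagrand~\cite{Tal}, and were brought to monotonicity testing by Belovs and Blais~\cite{BB}. Combining such terms with a threshold on about $\sqrt n$ further variables is the idea of~\cite{CDLNS}, building on~\cite{PRW}. The ingredients that we add are the clusters and the analysis at distance close to $1/2$. To compare the two distributions we use the polynomial method~\cite{BBCMW} and interpolate in the size of a cluster, in the spirit of the collision lower bound~\cite{AS} and of Zhandry's small-range distributions~\cite{Zha}.

\section{Preliminaries}\label{sec:prelim}

Inner products and norms of functions on $\{0,1\}^n$ refer to the uniform measure, so $\ip{\phi}{\psi}=\E_x[\phi(x)\psi(x)]$. We write $|x_S|$ for the number of ones of $x$ among the coordinates in $S$.

\begin{definition}
For Boolean $f$ and $g$ let
$\dist(f,g)=\Pr_x[f(x)\neq g(x)]=\frac12-\frac12\ip{2f-1}{2g-1}$.
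A function $f$ is \emph{$\eps$-close} to a class if $\dist(f,g)\leq\eps$ for some $g$ in the class, and it is \emph{$\eps$-far} from the class if $\dist(f,g)\geq\eps$ for all such $g$.
\end{definition}

\begin{definition}
Let $R\seq[n]$. A real function on the hypercube is \emph{$R$-monotone} if it is non-increasing in the coordinates of $R$ and non-decreasing in all the others. A Boolean function is \emph{monotone} if it is $\emptyset$-monotone, and \emph{unate} if it is $R$-monotone for some $R$.
\end{definition}

We rely on the following standard facts.

\begin{proposition}\label{prop:facts}
\leavevmode
\begin{enumerate}
\item[(a)] {\rm(Harris~\cite{Har})} If $\phi$ and $-\psi$ are $R$-monotone, then $\ip{\phi}{\psi}\leq\E[\phi]\,\E[\psi]$.
\item[(b)] {\rm(Hoeffding~\cite[Theorems 1 and 4]{Hoe})} For uniform $x\in\{0,1\}^w$ and $s\geq0$ we have $\Pr[|x|\leq w/2-s]\leq e^{-2s^2/w}$. If $S\seq[n]$ is fixed, $U$ is a uniform $t$-subset of $[n]$, and $\lambda>0$, then $\E[\lambda^{|U\cap S|}]\leq e^{(\lambda-1)t|S|/n}$.
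\item[(c)] {\rm(McDiarmid~\cite{McD})} Let $Z$ be a function of $L$ independent random variables, such that changing one of them changes $Z$ by at most $c$. Then $\Pr[Z>\E[Z]+a]\leq e^{-2a^2/(Lc^2)}$ for all $a>0$.
\item[(d)] {\rm(Beals et al.~\cite{BBCMW})} The acceptance probability of a randomized or quantum algorithm that makes at most $q$ queries to $f$ is a real multilinear polynomial of degree at most $2q$ in the values $f(x)$.
\item[(e)] {\rm(A.~A.~Markov, see~\cite{Che})} If a real polynomial $Q$ of degree at most $J$ maps $[0,a]$ into an interval of length $H$, then $|Q'|\leq J^2H/a$ on $[0,a]$.
\end{enumerate}
\end{proposition}

We also need a bound on the correlation of functions that share few variables.

\begin{proposition}\label{prop:overlap}
Suppose that $\phi,\psi\geq0$ depend only on the coordinates in $W$ and in $W'$, respectively. Then $\ip{\phi}{\psi}\leq2^{|W\cap W'|}\,\E[\phi]\,\E[\psi]$.
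\end{proposition}

\begin{proof}
Given the coordinates in $W\cap W'$, the two functions are independent, and the conditional mean of $\phi$ is at most $2^{|W\cap W'|}\E[\phi]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We start by fixing the parameters. Let $\alpha=\delta/10<1/40$, and let
\[
w=2\Big\lfloor\frac{\alpha\sqrt n}{2}\Big\rfloor,\qquad
s=\Big\lceil\sqrt{3w\ln(1/\alpha)}\Big\rceil,\qquad
\theta=\frac w2-s,\qquad
\ell=\Big\lfloor\frac{w}{32s}\Big\rfloor,\qquad
k=\Big\lfloor\frac{\eps\ell}{100}\Big\rfloor .
\]
If $C$ is large enough, then the assumption $\kappa\geq C\ln n$ gives $w/\ln(1/\alpha)=\Theta(\kappa^2/\eps^2)$, $\ell=\Theta(\kappa/\eps)$ and $k=\Theta(\kappa)$, where the implied constants do not depend on $C$. It also gives
\[
1\leq k\leq\ell\leq s\leq w/8\qquad\text{and}\qquad 2^w\geq100n .
\]

For disjoint sets $T,A\seq[n]$ of size $w$, the \emph{tube} $B=B_{T,A}$ is the Boolean function
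\[
B(x)=1\iff |x_T|=w\ \text{ and }\ |x_A|\leq\theta .
\]
Its \emph{support set} is $W=T\cup A$. A \emph{random tube on $W$} is obtained by choosing $T$ uniformly among the $w$-subsets of $W$. A \emph{random tube} is a random tube on a uniform $2w$-subset of $[n]$. Put
\[
b(u)=2^{-w}\binom wu,\qquad \eta=\sum_{u\leq\theta}b(u),\qquad \beta=2^{-w}\eta,\qquad N=\frac{\ln2}{\beta}.
\]
Every tube has mean $\beta$, and $\eta\leq\alpha^6$ by Proposition~\ref{prop:facts}(b). For each real $z\geq0$, the procedure below defines a distribution $\D_z$ on Boolean functions. The expected number of tubes is $N$ for every $z$.

\begin{algorithm}[H]
\begin{algorithmic}[1]
\Procedure{Random function}{$z$}
\If{$z=0$}
  \State Draw $\Poi(N)$ independent random tubes.
\Else
  \For{each of $\Poi(N/z)$ clusters, independently}
    \State Choose a uniform set $W\seq[n]$ of size $2w$.
    \State Draw $\Poi(z)$ independent random tubes on $W$.
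  \EndFor
\EndIf
\State \Return the OR of all the tubes drawn.
\EndProcedure
\end{algorithmic}
\end{algorithm}

It remains to choose the size of a cluster. Fix $W$, and fix a point $x$ with $|x_W|=w+u$. If $u<0$, no tube on $W$ has $|x_T|=w$. If $0\leq u\leq w$, a random tube on $W$ has $|x_T|=w$ with probability
\[
p(u)=\binom{w+u}{w}\Big/\binom{2w}{w},
\]
and in that event $|x_A|=u$. Note that $p(u+1)/p(u)=(w+u+1)/(u+1)\geq2$ for $u<w$. We set $m=1/p(\theta+k)$. Then, for every $W$ and \emph{every} $x$, a random tube $B$ on $W$ satisfies
\begin{equation}\label{eq:sparse}
\Pr[B(x)=1]\leq p(\theta)\leq 2^{-k}/m .
\end{equation}

The theorem follows from three claims. The first two locate $\D_m$ and $\D_0$ relative to the properties, and the third says that they are hard to tell apart.

\begin{claim}\label{claim:close}
With probability at least $0.95$, a function $f\sim\D_m$ is $\eps$-close to monotone.
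\end{claim}

\begin{proof}
We first bound $b(u)$ near $\theta$. For $\theta-\ell\leq u<\theta+\ell$ we have $w/2-2s\leq u<w/2$, and hence
\[
1\leq\frac{b(u+1)}{b(u)}=\frac{w-u}{u+1}\leq\frac{w/2+2s}{w/2-2s}\leq1+\frac{16s}{w}.
\]
So $b(\theta+\ell)\leq e^{32s\ell/w}\,b(\theta-\ell)\leq e\cdot b(\theta-\ell)$. Since $\eta\geq\ell\cdot b(\theta-\ell)$, we get
\begin{equation}\label{eq:flat}
b(u)\leq e\eta/\ell\qquad\text{for all }u\leq\theta+\ell .
\end{equation}

Let $g$ be the OR of the terms $\bigwedge_{i\in T}x_i$ over all the tubes $B_{T,A}$ that were drawn. Then $g$ is monotone and $g\geq f$. If $g(x)\neq f(x)$, then some cluster has $|x_W|=w+u$ with $u>\theta$ and contains a tube with $|x_T|=w$. Given $W$ and $x$, a cluster contains such a tube with probability at most $\min\{1,m\,p(u)\}$. Let $h(u)=4^{-w}\binom{2w}{w+u}$ be the probability that a uniform $x$ has $|x_W|=w+u$. A union bound over the clusters gives
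\[
\E[\dist(f,g)]\leq\frac Nm\sum_{u=\theta+1}^{w}h(u)\min\{1,m\,p(u)\}.
\]
We have the identity $h(u)p(u)=2^{-w}b(u)$. Moreover, $h(u+1)/h(u)=(w-u)/(w+u+1)\leq1/2$ for $u\geq\theta\geq3w/8$, and so
\[
\frac1m\sum_{u>\theta+k}h(u)\leq\frac{h(\theta+k)}{m}=2^{-w}b(\theta+k).
\]
Splitting the sum at $\theta+k$ and applying~\eqref{eq:flat}, we obtain
\[
\E[\dist(f,g)]\leq N2^{-w}\Big(\sum_{u=\theta+1}^{\theta+k}b(u)+b(\theta+k)\Big)
\leq\frac{e\ln2\cdot(k+1)}{\ell}\leq\frac{\eps}{20}.
\]
Hence $\Pr[\dist(f,g)>\eps]\leq1/20$.
\end{proof}

\begin{claim}\label{claim:far}
With probability at least $0.98$, a function $f\sim\D_0$ is $(1/2-\delta)$-far from unate.
\end{claim}

\begin{proof}
By Chebyshev's inequality, with probability at least $0.99$ the number $L$ of tubes satisfies $|L-N|\leq10\sqrt N$. Condition on such a value of $L$. Then $|L\beta-\ln2|\leq10\sqrt\beta\leq10\alpha^3$, which implies
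\begin{equation}\label{eq:L}
L\beta\leq1,\qquad |2(1-\beta)^L-1|\leq\alpha/3,\qquad (1-\beta)^{-L}\leq3 .
\end{equation}
The tubes $B_1,\dots,B_L$ are independent. Denote their support sets by $W_1,\dots,W_L$. Fix $R\seq[n]$, and let
\[
\Gamma_R=\max\big\{\ip{G}{2f-1}\;:\;G:\{0,1\}^n\to\{-1,1\}\text{ is $R$-monotone}\big\}.
\]
The main task is to prove that $\E[\Gamma_R]\leq13\alpha$.

\medskip\noindent\emph{Spreading a tube.}
For a tube $B=B_{T,A}$ let $V=(T\cap R)\cup(A\setminus R)$, and let $\wt B$ be the average of $B$ over the coordinates in $V$. This is a non-negative function of mean $\beta$ that depends only on $T\cup A$. In each coordinate of $V$, the tube is monotone in the direction opposite to the one prescribed by $R$. Apply Proposition~\ref{prop:facts}(a) for each setting of the coordinates outside $V$. It shows that if $G$ is $R$-monotone and $M\geq0$ does not depend on $T\cup A$, then
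\begin{equation}\label{eq:harris}
\ip{G}{M\cdot(B-\wt B)}\leq0 .
\end{equation}

We need two estimates for a random tube. First, averaging over $T\cap R$ gives $\wt B\leq2^{-|T\cap R|}$. Averaging over $A\setminus R$ gives $\wt B\leq\Pr_x[|x_{A\setminus R}|\leq\theta]\leq\eta\,2^{|A\cap R|}$, where the last step holds because $x$ vanishes on $A\cap R$ with probability $2^{-|A\cap R|}$. Put $\mu=w|R|/n$. By Proposition~\ref{prop:facts}(b),
\[
\E\|\wt B\|_\infty\leq\min\{e^{-\mu/2},\eta e^{\mu}\}\leq(e^{-\mu/2})^{2/3}(\eta e^{\mu})^{1/3}=\eta^{1/3}\leq\alpha^2 .
\]
Therefore
\begin{equation}\label{eq:l2}
\E\|\wt B\|_2^2\leq\beta\alpha^2 .
\end{equation}
Second, for the support sets $W,W'$ of two independent random tubes, the same proposition gives
\begin{equation}\label{eq:xi}
\E\big[2^{|W\cap W'|}-1\big]\leq e^{4w^2/n}-1\leq5\alpha^2 .
\end{equation}
Let $\ov B(x)=\E[\wt B(x)]$, where the expectation is over the tube. This is a fixed function of mean $\beta$. By Proposition~\ref{prop:overlap} and~\eqref{eq:xi},
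\begin{equation}\label{eq:drift}
\|\ov B-\beta\|_2^2=\E\ip{\wt B}{\wt B'}-\beta^2\leq5\alpha^2\beta^2 .
\end{equation}

\medskip\noindent\emph{Adding the tubes one at a time.}
Define
\[
M_j=(1-\beta)^{-j}\prod_{i\leq j}(1-B_i),\qquad
M_j'=(1-\beta)^{-(j-1)}\prod_{\substack{i<j\\ W_i\cap W_j=\emptyset}}(1-B_i),
\]
so that $M_0=1$. By~\eqref{eq:L} these functions take values in $[0,3]$. The function $M'_j$ does not depend on the coordinates in $W_j$, and
\begin{equation}\label{eq:Mdiff}
0\leq M_j'-M_{j-1}\leq3\sum_{\substack{i<j\\ W_i\cap W_j\neq\emptyset}}B_i .
\end{equation}
As $2f-1=1-2(1-\beta)^LM_L$, it follows from~\eqref{eq:L} that $2f-1$ and $1-M_L$ differ by at most $\alpha$ at every point. Telescoping, we write
\begin{equation}\label{eq:decomp}
(1-\beta)(1-M_L)=\sum_{j=1}^LM_{j-1}(B_j-\beta)=\sum_{j=1}^LM_j'(B_j-\wt B_j)+Y_1+Y_2+Y_3,
\end{equation}
where
\[
Y_1=\sum_j(M_{j-1}-M_j')(B_j-\wt B_j),\qquad
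Y_2=\sum_jM_{j-1}(\wt B_j-\ov B),\qquad
Y_3=\sum_jM_{j-1}(\ov B-\beta).
\]
By~\eqref{eq:harris}, the sum $\sum_jM_j'(B_j-\wt B_j)$ has a non-positive inner product with every $R$-monotone $G$. This holds for every outcome of the tubes, so $G$ is allowed to depend on them. Hence
\[
\Gamma_R\leq\alpha+\frac{\|Y_1\|_1+\|Y_2\|_1+\|Y_3\|_1}{1-\beta}.
\]

We bound the three norms in expectation. For $Y_1$ we use~\eqref{eq:Mdiff}, Proposition~\ref{prop:overlap}, the inequality $2^t\leq2(2^t-1)$ for $t\geq1$, and~\eqref{eq:xi}:
\[
\E\|Y_1\|_1\leq3\sum_{i<j}\E\Big[\mathbf 1_{W_i\cap W_j\neq\emptyset}\,\ip{B_i}{B_j+\wt B_j}\Big]
\leq3\cdot\frac{L^2}{2}\cdot2\beta^2\cdot10\alpha^2\leq30\alpha^2\leq\alpha .
\]
For each fixed $x$, the summands of $Y_2(x)$ are martingale differences, because the $j$'th tube is independent of $M_{j-1}$. So~\eqref{eq:l2} gives
\[
\E\|Y_2\|_2^2\leq9L\cdot\E\|\wt B\|_2^2\leq9\alpha^2,
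\]
and thus $\E\|Y_2\|_1\leq3\alpha$. Finally, \eqref{eq:drift} gives $\|Y_3\|_1\leq3L\cdot\sqrt5\,\alpha\beta\leq7\alpha$. Altogether $\E[\Gamma_R]\leq\alpha+11\alpha/(1-\beta)\leq13\alpha$.

\medskip\noindent\emph{All directions at once.}
Replacing one tube changes $f$ on a set of measure at most $2\beta$, and so it changes $\Gamma_R$ by at most $4\beta$. By Proposition~\ref{prop:facts}(c), and since $L\beta\leq1$ and $\beta\leq2^{-w}\alpha^2$,
\[
\Pr[\Gamma_R>14\alpha]\leq e^{-\alpha^2/(8\beta)}\leq e^{-2^w/8}\leq e^{-12n}.
\]
Thus, with probability at least $0.99$, all $2^n$ sets $R$ have $\Gamma_R\leq14\alpha$. In that case every unate $g$ satisfies $\dist(f,g)\geq1/2-7\alpha\geq1/2-\delta$.
\end{proof}

\begin{claim}\label{claim:indist}
Consider a randomized or quantum algorithm that makes at most $q\geq1$ queries, and let $P(z)$ be the probability that it accepts $f\sim\D_z$. Then
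\[
|P(m)-P(0)|\leq\frac1{32}+\frac{300\,n^2q^3}{2^k}.
\]
\end{claim}

\begin{proof}
Let $D=2q$. By Proposition~\ref{prop:facts}(d), the probability of accepting a fixed $f$ has the form
\[
\acc(f)=\sum_{\substack{X\seq\{0,1\}^n\\ |X|\leq D}}c_X\prod_{x\in X}(1-f(x)).
\]
By M\"obius inversion, $c_X$ is a signed sum of $2^{|X|}$ values of $\acc$, each of which lies in $[0,1]$. There are at most $2^{(n+1)D}$ sets $X$ in the sum, so $\sum_X|c_X|\leq2^{(n+2)D}$. Averaging over $f$ gives $P(z)=\sum_Xc_X\Phi_X(z)$, where $\Phi_X(z)$ is the probability that $f\sim\D_z$ vanishes on $X$.

Let $\pi_W=\pi_W(X)$ be the probability that a random tube on $W$ is non-zero somewhere on $X$. A cluster on $W$ vanishes on $X$ with probability $e^{-z\pi_W}$. Hence, for $z>0$,
\[
\Phi_X(z)=\exp\Big(-\frac Nz\,\E_W\big[1-e^{-z\pi_W}\big]\Big)
=\exp\Big(-N\cdot\E_W\Big[\pi_W\int_0^1e^{-tz\pi_W}\,dt\Big]\Big).
\]
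The last expression is correct for $z=0$ as well, and it is an entire function of $z$. We use it to extend $\Phi_X$ and $P$ to the complex plane.

Let $r=1/(D\,p(\theta))$. By~\eqref{eq:sparse} we have $\pi_W\leq D\,p(\theta)=1/r$. For complex $z$ with $|z|\leq r$ and for $t\in[0,1]$, the number $tz\pi_W$ has absolute value at most $1$, so $e^{-tz\pi_W}$ has a positive real part. It follows that $|\Phi_X(z)|\leq1$, and therefore
\[
|P(z)|\leq2^{(n+2)D}\qquad\text{for all }|z|\leq r .
\]
By Cauchy's estimate, the $j$'th Taylor coefficient of $P$ at $0$ is at most $2^{(n+2)D}r^{-j}$ in absolute value. Let $Q$ be the Taylor polynomial of degree $J=(n+2)D+5\leq8nq$. It has real coefficients, $Q(0)=P(0)$, and $|P-Q|\leq2^{(n+2)D-J}=1/32$ on $[0,r/2]$. On this interval $P$ is a probability, so the values of $Q$ lie in an interval of length $17/16$.

By~\eqref{eq:sparse} we have $m/r\leq2q\cdot2^{-k}$. If $m>r/2$, then $4q>2^k$ and the claim is trivial. Otherwise, Proposition~\ref{prop:facts}(e) yields
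\[
|Q(m)-Q(0)|\leq m\cdot\frac{17J^2}{8r}\leq\frac{17}{8}\cdot64n^2q^2\cdot\frac{2q}{2^k}\leq\frac{300\,n^2q^3}{2^k}.
\]
Adding $|P(m)-Q(m)|\leq1/32$ completes the proof.
\end{proof}

We can now put the three claims together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take an algorithm as in the theorem that makes at most $q$ queries, and define $P$ as in Claim~\ref{claim:indist}. Claim~\ref{claim:close} gives $P(m)\geq0.95\cdot\frac23$, and Claim~\ref{claim:far} gives $P(0)\leq\frac13+0.02$. Hence $P(m)-P(0)\geq1/4$, and in particular $q\geq1$. By Claim~\ref{claim:indist} we get $300\,n^2q^3\geq2^k/5$, so that
\[
q\geq\frac{2^{k/3}}{12n}.
\]
Recall that $k=\Theta(\kappa)$, with constants independent of $C$, and that $\kappa\geq C\ln n$. For a large enough $C$ the right-hand side is therefore at least $2^{\kappa/C}$.
\end{proof}

\end{document}
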